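\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\fact}[2]{\par\smallskip\noindent\textbf{(#1)}\ \emph{#2}\par\smallskip}
\newtheorem*{theorem}{Theorem}

\begin{document}
\title{Birational Symplectomorphisms and Y-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that every birational symplectomorphism of a complex algebraic torus, in any dimension, is up to a translation of the form
\begin{equation*}
 x^m\longmapsto x^{Lm}\prod_{j=1}^r
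 F_j\left(t_1x^{n_1},\dots,t_rx^{n_r}\right)^{\langle n_j',m\rangle},
\end{equation*}
where the \(F_j\) are Laurent polynomials with rational coefficients and the constants \(t_i\) are free: the map stays birational and symplectic when they are varied independently. The \(F_j\) express one seed of an upper cluster algebra through another, so the general map comes from a change of Y-variables, as the pentagon map does. The proof runs the minimal model program in a family of blown-up toric varieties.
\end{abstract}
\maketitle

\section{Pentagon Map}
Let \(x\) and \(y\) be commuting variables. The map
\begin{equation*}
 (x,y)\longmapsto\left(y,\frac{1-y}x\right)
\end{equation*}
is one step of the Y-system \(Y_{k-1}Y_{k+1}=1-Y_k\), whose q-commuting version governs Volkov's five-factor relation~\cite{v}. It has order five and preserves \(\dlog x\wedge\dlog y\). Blanc~\cite{b}, confirming a conjecture of Usnich~\cite{u}, proved that this map, \(SL_2(\Z)\) and the translations of the torus generate all birational maps preserving that form.

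Now let \(\Lambda\) be a lattice of any rank \(N\) with a unimodular skew form \(\langle\,,\rangle\), and let \(T\) be the complex torus with characters \(x^m\), \(m\in\Lambda\). Each \(n\in\Lambda\) gives a cocharacter \(v_n=\langle n,\cdot\rangle\), and \(\omega\) is the invariant two-form with \(\omega(v_n,v_{n'})=\langle n,n'\rangle\). A \emph{birational symplectomorphism} is a birational map \(\varphi\colon T\dashrightarrow T\) with \(\varphi^*\omega=\omega\). The basic examples are the mutations
\begin{equation*}
 x^m\longmapsto x^m(1+cx^n)^{\langle n,m\rangle},
\end{equation*}
which are Hamiltonian flows of the dilogarithm and classical limits of conjugation by the q-exponential.

A product of mutations has two evident features. Its constants \(c\) may be changed at will, and it is described by a cluster algebra, in the geometric form due to Gross, Hacking and Keel~\cite{ghk}. For \(N=2\), Blanc's theorem passes these features on to every \(\varphi\). In higher dimensions the question of factorization into mutations was raised, for volume preserving maps, by Hacking and Keel~\cite{hk} and by Corti~\cite{c}. We will establish both features for every \(N\) without factorizing anything.

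\section{Seeds}
A \emph{seed} (with principal coefficients~\cite{fz}) consists of algebraically independent elements \(z_1,\dots,z_r,t_1,\dots,t_r\) and a skew-symmetric integer matrix \(B\). Put
\begin{equation*}
 y_j=t_j\prod_iz_i^{B_{ij}},\qquad
 z_j^*=z_j^{-1}(1+y_j)\prod_iz_i^{\max(-B_{ij},0)}.
\end{equation*}
Let \(\cU(z,t,B)\) be the intersection of \(\Q[z^{\pm1},t^{\pm1}]\) with the \(r\) Laurent rings obtained by replacing one \(z_j\) by \(z_j^*\). By Berenstein, Fomin and Zelevinsky~\cite{bfz}, this is the upper cluster algebra, with the coefficients inverted, and mutation of the seed does not change it. Our goal is the following.

\begin{theorem}
Let \(\varphi\) be a birational symplectomorphism of \(T\). There are vectors \(n_1,\dots,n_r\) and \(n_1',\dots,n_r'\), each list generating \(\Lambda\), and a point \(a\in(\C^*)^r\), with the following properties. Take a seed with \(B_{ij}=\langle n_i,n_j\rangle\) and identify \(x^m\) with \(\prod_iz_i^{\langle n_i,m\rangle}\), so that \(y_j=t_jx^{n_j}\).

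\emph{(i)} There is a second seed, with \(B'_{ij}=\langle n_i',n_j'\rangle\), such that
\begin{equation*}
 \cU(z',t',B')=\cU(z,t,B),\qquad z_j'=z^{g_j}F_j(y),\qquad t_j'=\kappa_jt^{c_j}.
\end{equation*}
Here \(F_j\in\Q[y^{\pm1}]\), \(\kappa_j\in\Q^*\), \(g_j\in\Z^r\), and the \(c_j\) are a basis of \(\Z^r\).

\emph{(ii)} There is a linear map \(L\colon\Lambda\to\Lambda\) such that, for all \(t\) in a Zariski open neighborhood of \(a\), the formula
\begin{equation}\label{main}
 \Phi_t^*x^m=\prod_j(z_j')^{\langle n_j',m\rangle}
 =x^{Lm}\prod_jF_j\left(t_1x^{n_1},\dots,t_rx^{n_r}\right)^{\langle n_j',m\rangle}
\end{equation}
defines a birational symplectomorphism \(\Phi_t\). The map \(\varphi\) is \(\Phi_a\) followed by a translation.
\end{theorem}

The difficulty is that \(\varphi\) might owe its existence to some coincidence among its constants. That it does not is a logarithmic relative of Huybrechts' theorem on deformations of birational hyperk\"ahler manifolds~\cite{h}. Our method, running the minimal model program on the total space of a family and watching the central fiber, is borrowed from de Fernex and Hacon~\cite{dh}. Their hypotheses on singularities fail here, since our boundary has coefficient one. The two-form will take the place of those hypotheses.

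\section{Towers}
By a divisor \emph{over} \(T\) we mean a prime divisor on some normal birational model, considered as a valuation. Let \(\Omega\) be the top power of \(\omega\). Along any such divisor \(\Omega\) has at most a simple pole. It has a pole exactly along the toric divisors \(D_n\), where \(n\) is primitive and \(\ord_{D_n}x^m=\langle n,m\rangle\). Since \(T\) is smooth, \(\Omega\) vanishes along every exceptional divisor centered in \(T\). Hence:

\fact{A}{If \(\Omega\) and all the \(x^m\) have order zero along \(E\), then \(E\) is a divisor of \(T\).}

Call \(E\) \emph{symplectic} if \(\omega\) is regular and nondegenerate at its generic point. To produce examples, take a primitive \(n\), a number \(c\in\C^*\), and the subvariety
\begin{equation*}
 Z(n,c)=\{1+cx^n=0\}\subset D_n.
\end{equation*}
Blow it up. The strict transform of \(D_n\) is isomorphic to \(D_n\), so it contains a copy of \(Z(n,c)\), which we may blow up again. Denote the \(k\)-th divisor in this \emph{tower} by \(E(n,c,k)\).

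Put \(w=1+cx^n\) and \(u=x^m\), where \(\langle n,m\rangle=1\). Then \(E(n,c,k)\) is the monomial valuation in \((u,w)\) with weights \((k,1)\). Splitting off the span of \(n\) and \(m\), we have
\begin{equation*}
 \omega=\pm\dlog u\wedge\dlog x^n+\omega'',
\end{equation*}
where \(\omega''\) involves only the complementary characters. This expression is unchanged when \(u\) is replaced by \(u/w\). So every tower divisor is symplectic.

Conversely, let \(E\) be symplectic and not a divisor of \(T\). By (A), \(\ord_Ex^m=k\langle n,m\rangle\) for all \(m\), with \(n\) primitive and \(k>0\). The residue of \(\omega\) along \(E\) is \(\pm k\dlog x^n|_E\), and it must vanish. So \(x^n\) is constant on \(E\), that is, \(\ord_Ew\ge1\) for some \(c\). The log discrepancy of \(E\) for the normal crossing divisor \(uw=0\) is
\begin{equation*}
 1+\ord_E(\Omega/w)=1-\ord_Ew.
\end{equation*}
It is nonnegative, hence zero. So \(\ord_Ew=1\), and \(E\) is monomial in \((u,w)\). We have proved:

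\fact{B}{The symplectic divisors over \(T\) are the divisors of \(T\) and the \(E(n,c,k)\).}

\section{Family of Blow-ups}
Fix \(\varphi\), and write \(T'\) for its target. As \(\varphi\) preserves \(\Omega\), it permutes the toric divisors, and so induces a bijection \(\tau\) of the lattice.

Take a projective fan \(\Sigma_1\) refining the normal fans of the Newton polytopes of the numerators and denominators of \(\varphi\). On each of its maximal cones \(\tau\) is linear, and it is unimodular there because it is bijective on lattice points. Let \(\Sigma'\) be a smooth projective fan refining \(\tau\Sigma_1\). Then \(\Sigma=\tau^{-1}\Sigma'\) is a projective subdivision of \(\Sigma_1\), so it is smooth and projective too. Let \(X\) and \(X'\) be the corresponding toric varieties.

We call the torus fixed points of \(X\) \emph{corners}. At a corner every \(\varphi^*x^m\) is a monomial times a unit, so \(X\dashrightarrow X'\) is a local isomorphism there. All this persists under further smooth projective subdivisions of \(\Sigma\), accompanied by those of \(\Sigma'\).

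Let \(I\subset X\) be the indeterminacy locus. It contains no corner, hence no torus orbit. Let \(O\) be the orbit whose cone has \(n\) in its relative interior. The center of \(E(n,c,k)\) on \(X\) is the closure of \(O\), unless \(x^n\) is a character of \(O\). In that case it is the closure of the hypersurface \(1+cx^n=0\) in \(O\). But \(I\cap O\) contains only finitely many hypersurfaces. So \emph{only finitely many pairs \((n,c)\) have their towers centered in \(I\)}. Subdivision does not change this set of pairs, as the base ideal simply pulls back. Add more pairs if necessary, so that the vectors \(n\) generate \(\Lambda\).

Next subdivide \(\Sigma\) so that each of these \(n\) spans a ray, no cone crosses a hyperplane \(\langle\cdot,n\rangle=0\), and no cone contains two of these rays. Then \(x^n\) is a morphism \(D_n\to\mathbb P^1\). The closed subvarieties \(Z(n,c)\), for these \(n\) and all \(c\in\C^*\), are smooth, pairwise disjoint and transversal to the toric strata of \(D_n\). They miss the corners.

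For each of our pairs, restrict the base ideal of \(X\dashrightarrow X'\) to \(D_n\), and let \(\mu\) be its order along \(Z(n,c)\). As long as \(\mu>0\), one blow-up in the tower lowers \(\mu\), by the multiplicity of the ideal along \(Z(n,c)\). So after \(\mu\) steps the map is defined at the generic point of the next center. Make a list
\begin{equation*}
 (n_1,a_1),\dots,(n_r,a_r)
\end{equation*}
in which each pair is repeated \(\max(\mu,1)\) times.

Let \(S=(\C^*)^r\), with coordinates \(t_i\). In \(X\times S\) blow up the subvarieties \(Z(n_i,t_i)\) one after another, each taken in the current strict transform of \(D_{n_i}\times S\). We get a smooth projective family \(\cY\to S\). The strict transform \(\cD\) of the toric boundary has relative simple normal crossings, and \(\omega\) is fiberwise symplectic on \(\cY\setminus\cD\).

Let \((Y,D)\) be the fiber over \(a\), which we call central. Every stratum of \(D\) contains a corner. Let \(U\subset Y\) be the domain of definition of \(Y\dashrightarrow X'\). It contains the corners, and its complement has codimension at least two. By (B) and the choice of the list:

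\fact{C}{The center on \(Y\) of every symplectic divisor meets \(U\).}

In particular, every divisor of \(T'\) is a divisor of \(Y\), since its center on \(Y\) dominates it. The same holds for the toric divisors of \(X'\) by construction.

Pull back a very ample line bundle \(A'\) from \(X'\) to \(U\) and extend it to \(Y\). It extends further to a line bundle \(\cL\) on \(\cY\), because \(\Pic Y\) is generated by toric and exceptional divisors. Since all divisors of \(X'\) appear on \(Y\),
\begin{equation}\label{sections}
 H^0(Y,k\cL)=H^0(X',kA')\qquad(k\ge0).
\end{equation}
To deform \(\varphi\), we have to extend these sections to \(\cY\).

\section{Flops}
From now on we shrink \(S\) freely to affine neighborhoods of \(a\). Fix an ample divisor \(A\) on \(\cY\) and put \(\cL_s=\cL+sA\), for rational \(s\ge0\). Strict transforms of divisor classes keep their names.

A \emph{model} is a normal \(\Q\)-factorial variety \(\cY'\), projective over \(S\), with a birational map \(\cY\dashrightarrow\cY'\) over \(S\) that is an isomorphism in codimension one and an isomorphism near \(U\). Let \(\cD'\) be the transform of \(\cD\), and \((Y',D')\) the central fiber. We first examine that fiber.

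Let \(H\) be the sum of the divisors \(t_i=a_i\). The form \(\Omega\wedge\bigwedge_i\dlog(t_i-a_i)\) has divisor \(-\cD-H\) on \(\cY\) and \(-\cD'-H\) on \(\cY'\), so the two pairs have the same discrepancies. Every log canonical center of the first contains a corner, and the two pairs are isomorphic there. Hence \((\cY',\cD'+H)\) is dlt, and each of its log canonical centers contains a corner.

A dlt pair is Cohen--Macaulay. The irreducible components of an intersection of its coefficient one divisors are normal log canonical centers of the expected codimension~\cite[Theorem~4.16]{k}. It follows that \(Y'\) is irreducible, reduced and normal, and that \(\cY'\) is flat over \(S\) near \(Y'\). By adjunction, \((Y',D')\) is dlt and \(K_{Y'}+D'\sim0\).

Suppose that \(Y'\setminus U\) contains a divisor \(E\). It is not a component of \(D'\), for these contain corners. At its generic point \(\cY'\) is smooth over \(S\). The relative form \(\omega\) is regular and nondegenerate on \(\cY'\setminus\cD'\) in codimension one, and therefore at that point as well. So \(E\) is symplectic. By (C) its center on \(Y\) meets \(U\), and then so does its center on \(Y'\), which is \(E\) itself. This contradiction proves the key fact:

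\fact{D}{In every model, \(Y'\setminus U\) has codimension at least two in \(Y'\).}

Thus the multiples of \(\cL_s\) have the same sections on \(Y'\) as on \(Y\).

The standard theorems ask for klt pairs, which we get from two remarks. First, suppose a multiple of a divisor \(R\) is free at the corners and defines a birational map that is an isomorphism near them. Then for any \(\Q\)-Cartier \(M\) and small rational \(\delta>0\),
\begin{equation}\label{avoid}
 R+\delta M\sim_\Q\Gamma\ge0,\qquad\text{with \(\Gamma\) missing the corners.}
\end{equation}
Indeed, resolve the map away from the corners, push a multiple of \(M\) forward to the image, and twist until it is globally generated. Second, if \(R+\delta D\sim_\Q\Gamma\) as in \eqref{avoid}, then for small rational \(\epsilon>0\),
\begin{equation}\label{klt}
 \Delta=(1-\epsilon\delta)D+\epsilon\Gamma\quad\text{is klt, and}\quad
 K+\Delta\sim_\Q\epsilon R,
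\end{equation}
because \(\Gamma\) contains no log canonical center. This applies equally to \((Y,D)\), \((Y',D')\) and \((\cY,\cD)\).

Call \(s\) \emph{good} if \(\cL_s\) is nef on the central fiber \(Y'\) of some model. All large \(s\) are good. For a good \(s\), apply \eqref{avoid} on \(Y\) and \eqref{klt} on \(Y'\), with \(R=\cL_s\), which is big. The base point free theorem and Kawamata--Viehweg vanishing show that \(\cL_s\) is semiample on \(Y'\) and that \(H^1(Y',k\cL_s)=0\) for sufficiently divisible \(k>0\). By flatness and base change:

\fact{E}{If \(s\) is good, all sections of sufficiently divisible multiples of \(\cL_s\) extend from \(Y'\) to \(\cY'\), and \(\cL_s\) is semiample on \(\cY'\).}

\emph{If \(s>0\) is good, so is \(s-\delta\) for all small rational \(\delta>0\).} The contraction of \(\cY'\) given by (E) has connected fibers, and each corner is isolated in its fiber. So it is birational, and an isomorphism near the corners. Apply \eqref{avoid} with \(R=\cL_s\) and \(M=\cD'-2A\), transform \(\Gamma\) to \(\cY\), and add a general member of \(\delta A\). The result is in the class \(\cL_{s-\delta}+\delta\cD\). So \eqref{klt} gives a big klt boundary \(\Delta\) on \(\cY\) with \(K+\Delta\sim_\Q\epsilon\cL_{s-\delta}\).

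For a big klt boundary, the minimal model program with scaling exists and terminates~\cite[Corollary~1.4.2]{bchm}. Run it over \(S\). We check that it takes models to models. By (D), a multiple of \(\cL_{s-\delta}\) on the central fiber of a model has no base points in \(U\). So the curves contracted at the next step, being negative, miss \(U\). The contraction is therefore birational and an isomorphism near \(U\). An exceptional divisor meeting the central fiber would cut out a divisor in it, contrary to (D). So after shrinking \(S\) the contraction is small or trivial, and the step produces another model. On the last one \(\cL_{s-\delta}\) is nef.

\emph{The descent cannot stall.} Apply \eqref{avoid} and \eqref{klt} on \(Y\) to \(R=\cL\) and \(R=A\), taking \(M=D-A\) and adding back a general member of \(\delta A\). Both classes are then positive multiples of klt adjoint divisors whose boundaries contain an ample divisor. Hence \(\bigoplus_{i,j\ge0}H^0(Y,i\cL+jA)\) is finitely generated~\cite[Corollary~1.1.9]{bchm}. Consequently, finitely many rational points cut \([0,\infty)\) into closed intervals on which the asymptotic order of vanishing of \(\cL_s\) along every divisor over \(Y\) is an affine function of \(s\)~\cite[\S4]{elmnp}.

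By (D), computing these orders on \(Y'\) instead of \(Y\) changes them by affine functions of \(s\). Let \(s\) be good and interior to one of the intervals. The orders on the corresponding \(Y'\) are affine and nonnegative on that interval and vanish at \(s\), so they vanish on all of it. Thus \(\cL_{s'}\) is nef on \(Y'\) for every \(s'\) in the interval, and its left endpoint is good. Alternating the two steps finitely many times, we conclude:

\fact{F}{The value \(s=0\) is good.}

\section{Deformed Map}
By (E), (F) and \eqref{sections}, \(\cL\) defines a birational morphism from a model onto a flat projective family \(\cX\to S\) with central fiber \(X'\). It is an isomorphism near the corners, and we may assume \(\cX\) smooth over \(S\).

Each component of \(\cD\) contains a corner, so it maps onto a divisor of \(\cX\). Index these divisors \(\cD_\rho\) by the primitive ray vectors \(\rho\) of \(\Sigma'\). The divisor of the relative form \(\Omega\) on \(\cX\) is \(-\sum\cD_\rho\). Restricting to \(X'\), we see that \(\cD_\rho\) cuts out exactly \(D_\rho\).

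The divisor \(\sum\langle\rho,m\rangle\cD_\rho\) is principal on \(X'\), and \(H^1(X',\mathcal O)=0\). So it is the divisor of a function \(\xi^m\) on \(\cX\) extending the character \(x^m\) of \(T'\). Choose these functions for a basis of \(\Lambda\) and extend multiplicatively. The monomials in \(\xi\) corresponding to sections of \(A'\) define a morphism \(\cX\to X'\times S\). It is an isomorphism on the central fiber, hence over a neighborhood of \(a\).

We now have birational maps \(T\dashrightarrow T'\), given by \(\xi\) for \(t\) near \(a\), and equal to \(\varphi\) at \(t=a\). They are symplectic. Indeed, \(\omega\) becomes a form on \(X'\) that is regular on \(T'\) and has logarithmic poles, so it is invariant. Its coefficients are its double residues at a corner. There each \(\xi^m\) is a unit times a monomial in \(x\) independent of \(t\), so the coefficients are the same as for \(t=a\).

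\section{Second Seed}
Put \(\Bbbk=\C(t)\). The generic fiber \(V\) of \(\cY\setminus\cD\) has as its prime divisors those of \(T_\Bbbk\) and the \(E_i=E(n_i,t_i,1)\). The map \(\cY_\Bbbk\dashrightarrow X'_\Bbbk\) extracts no divisor and contracts no boundary component. Since \(X\) and \(X'\) have the same Picard number, it contracts exactly \(r\) divisors \(G_1,\dots,G_r\) of \(V\). The remaining divisors of \(V\) are those of \(T'_\Bbbk\). Define \(n_j'\) by
\begin{equation*}
 \ord_{G_j}\xi^m=\langle n_j',m\rangle.
\end{equation*}

Being contracted, \(G_j\) is the only effective divisor in its class on \(\cY_\Bbbk\). The original family over \((\C^*)^r\) and all its divisor classes are defined over \(\Q\). They are also preserved by the action of \(T\) that translates \(x\) and fixes the \(y_i=t_ix^{n_i}\). So \(G_j\) is defined over \(\Q\) and is \(T\)-invariant. Its closure in \(T\times(\C^*)^r\) thus has an equation \(F_j(y)\in\Q[y^{\pm1}]\); we put \(F_j=1\) if \(G_j\) is one of the \(E_i\).

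Let \(\TT\) be the torus with coordinates \(z,t\). Since the \(n_i\) generate \(\Lambda\), it is the product of \(T\times(\C^*)^r\) and another torus \(T_0\). It carries the unimodular form
\begin{equation*}
 W=\sum_{i<j}B_{ij}\dlog z_i\wedge\dlog z_j+\sum_j\dlog t_j\wedge\dlog z_j,
\end{equation*}
whose terms involving \(z_j\) add up to \(\dlog y_j\wedge\dlog z_j\). Let \(\tilde E_j\) be the first tower divisor over \(z_j=1+y_j=0\), in the sense of Section~3 applied to \((\TT,W)\). It is the pullback of \(E_j\).

Let \(\cE\) consist of the divisors of \(\TT\) and the \(\tilde E_j\). All of them are symplectic for \(W\). Replacing \(z_j\) by \(z_j^*\) gives a torus with the same divisors as \(\TT\), except that \(1+y_j=0\) is replaced by \(\tilde E_j\). Hence \(\cU=\cU(z,t,B)\otimes\C\) is the Krull domain of functions regular along \(\cE\), and \(\cE\) is the set of its prime divisors.

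The localization \(\cU_\Bbbk=\cU\otimes_{\C[t^{\pm1}]}\Bbbk\) is spanned by \(T_0\)-eigenvectors \(z^gf\), with \(f\in\Bbbk(T)\). To such an element attach the divisor \(\operatorname{div}f+\sum g_iE_i\) on \(V\). This divisor determines the element up to \(\Bbbk^*\), and it is effective exactly when the element lies in \(\cU_\Bbbk\). (This is the Cox ring description of~\cite{ghk}.) Let \(z_j'=z^{g_j}F_j(y)\) be the element with divisor \(G_j\). It vanishes along a single member \(\tilde G_j\) of \(\cE\), to order one. Comparing divisors gives
\begin{equation}\label{xi}
 \xi^m=\gamma_m\prod_j(z_j')^{\langle n_j',m\rangle},\qquad\gamma_m\in\Bbbk^*.
\end{equation}
The \(n_j'\) generate \(\Lambda\). Otherwise \(\xi^m/\gamma_m\) would be a proper power for some primitive \(m\), first in \(\Bbbk(z)\) and hence in its subfield \(\Bbbk(T)=\Bbbk(T')\), which is impossible.

Any effective divisor on \(V\) agrees, away from the \(G_j\), with the divisor of a Laurent polynomial in \(\xi\). By \eqref{xi}, inverting the \(z_j'\) in \(\cU_\Bbbk\) therefore gives \(\Bbbk[z'^{\pm1}]\). So \(z',t\) are coordinates on a second torus \(\TT'\), birational to \(\TT\). Among the divisors dominating the \(t\)-space, those of \(\TT'\) are exactly the members of \(\cE\) other than the \(\tilde G_j\).

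To treat the remaining divisors, let \(\eta\) and \(\eta'\) be the standard invariant volume forms of \(\TT\) and \(\TT'\). By what we just saw, \(\eta/\eta'\) is a monomial in \(z'\) times some \(\gamma\in\Bbbk^*\). The monomial is trivial, since \(\eta\) has at most simple poles. Expand the \(z'\) as iterated Laurent series in \(z\) over \(\Bbbk\). Then \(\eta'/\eta\) has as its constant term the determinant of the leading exponents, so \(1/\gamma\in\Z\). By symmetry \(\gamma\in\Z\), and \(\eta=\pm\eta'\). Now (A) shows that a divisor \(h(t)=0\) of \(\TT\), along which all \(z_j'\) are units, is also the divisor \(h(t)=0\) of \(\TT'\). Thus:

\fact{G}{The set \(\cE\) consists of the divisors of \(\TT'\) and of \(\tilde G_1,\dots,\tilde G_r\).}

The logarithmic form \(W\) is then regular on \(\TT'\), hence invariant. Its coefficients are integers, again by taking leading exponents, and it is unimodular because \(\eta=\pm\eta'\). Modulo the \(dt_i\) it is the pullback of \(\omega\), whether by \(x\) or by \(\xi\). So \eqref{xi} gives
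\begin{equation*}
 W=\sum_{i<j}B'_{ij}\dlog z_i'\wedge\dlog z_j'
 +\sum_j\dlog t^{c_j}\wedge\dlog z_j'+(\text{terms in \(t\) alone}),
\end{equation*}
with \(B'_{ij}=\langle n_i',n_j'\rangle\) and some \(c_j\in\Z^r\).

Let \(C\) be the matrix with columns \(c_j\). The rows of \(B'\) span a direct summand \(\Lambda'\) of \(\Z^r\), since the \(n_j'\) generate \(\Lambda\). The rows of \(C\) generate \(\Z^r/\Lambda'\), since \(W\) is unimodular. Multiplying the \(z_j'\) by monomials in \(t\) keeps them in the form \(z^gF(y)\) and adds arbitrary elements of \(\Lambda'\) to the rows of \(C\). A surjection \(\Z^r\to\Z^r/\Lambda'\) lifts to an automorphism of \(\Z^r\), so we may arrange that \(C\in GL_r(\Z)\).

Apply (B) to \((\TT',W)\). Along \(\tilde G_j\) the coordinate \(z_j'\) has order one and all the others have order zero. So \(\tilde G_j\) is the first tower divisor over
\begin{equation*}
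 z_j'=1+y_j'=0,\qquad y_j'=\kappa_jt^{c_j}\prod_i(z_i')^{B'_{ij}},
\end{equation*}
for some \(\kappa_j\in\C^*\). This constant is rational because \(\tilde G_j\) is defined over \(\Q\). Put \(t_j'=\kappa_jt^{c_j}\). By (G), the seed \((z',t',B')\) leads to the same set \(\cE\) as the first one, and hence to the same upper cluster algebra. This is part~(i) of the theorem.

Finally, the closure of \(G_j\) in \(\cY\) is contracted, so it misses the corners and does not contain \(Y\). Hence \(F_j(y)\) does not vanish identically at \(t=a\). By \eqref{xi}, the \(\gamma_m\) are then regular and nonzero at \(a\), and they define a translation of \(T'\). The product in \eqref{xi} lies in \(\Bbbk(T)\), so its monomial part is of the form \(x^{Lm}\). Removing the translation from the maps of Section~6 leaves formula \eqref{main}, and part~(ii) is proved.

\section{Y-system}
The function \(y_j'\) is an eigenvector for the action of \(T\), and it equals \(-1\) on the invariant divisor \(G_j\). So it is invariant, which gives
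\begin{equation*}
 y_j'=\kappa_j\,y^{c_j}\prod_iF_i(y)^{B'_{ij}}.
\end{equation*}
This has the shape of Fomin and Zelevinsky's separation formula for the solutions of a Y-system~\cite{fz}. It now holds for an arbitrary birational symplectomorphism, with no sequence of mutations given.

There are only countably many formulas \eqref{main}. Each of them, with the translations, accounts for a constructible part of the constructible set of birational symplectomorphisms of a given degree. Over \(\C\), a countable constructible cover has a finite subcover. So \emph{in each dimension and degree, finitely many formulas \eqref{main} give all birational symplectomorphisms up to translation}. Also, choosing the parameters rational, we see that \emph{every birational symplectomorphism lies in an irreducible family in which those defined over \(\Q\) are Zariski dense}.

The theorem does not say that the two seeds are connected by mutations. Indeed, Zhou~\cite{z} found two cluster structures on one variety, for the Markov quiver, that are not so connected. Nor have we shown that the \(F_j\) can be taken with positive coefficients, as they can for mutations, or treated q-commuting variables.

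\end{document}
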